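\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\Ga}{\mathbb G_a}
\newcommand{\CL}{\mathcal L}\newcommand{\CP}{\mathcal P}\newcommand{\CV}{\mathcal V}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Tr}{Tr}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Non-vanishing of $p$-adic logarithms on abelian varieties: determinants and heights}
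\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Burungale, Skinner and Wan proved that no eigencomponent of the $p$-adic logarithm of a non-torsion point on a $\GL_2$-type abelian variety with real multiplication vanishes. We adjoin the integrals of the second kind and show that, for independent points, all minors of the resulting matrices are transcendental, including those of size $2\times2$. This follows from a vanishing criterion for a class of quadratic forms in the logarithms of a point on any abelian variety. We deduce a positive answer to a question of Poonen for universal vector extensions of $\GL_2$-type. We also show that the cyclotomic $p$-adic height of a non-torsion point on a CM abelian variety of any dimension is transcendental.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Logarithms of Heegner points}
The formula of Bertolini, Darmon and Prasanna \cite{BDP} relates a value of a $p$-adic $L$-function of a weight two newform to the $p$-adic logarithm of a Heegner point. The logarithm is taken along a single eigendifferential for the Hecke field, so when that field is not $\Q$ its non-vanishing is not formal. Burungale, Skinner and Wan settled the matter \cite[Thm.~1.1]{BSW}. Let $A/\Qb$ be an abelian variety, and let $F\subset\End^0(A)$ be a field of degree $\dim A$ with a real embedding. They show that $\log_\omega(x)\ne0$ for every non-torsion $x\in A(\Qb)$ and every non-zero $F$-eigendifferential $\omega\in\Omega^1_A$.

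\subsection{The question}
For each embedding $\sigma$ of $F$, the eigenspace $H^1_{\rm dR}(A)_\sigma$ is a plane, of which $\omega$ spans only the holomorphic line. Every class $\eta$ in this plane has a $p$-adic logarithm $\log_\eta$. It is defined on the universal vector extension $A^\natural$ of $A$, and for $x\in A(\Qb)$ the choice of a lift $\tilde x\in A^\natural(\Qb)$ affects $\log_\eta(\tilde x)$ only by an algebraic number. So a basis $\omega,\eta$ of $H^1_{\rm dR}(A)_\sigma$ and points $x_1,\dots,x_r$ give a matrix
\begin{equation}\label{eq:M}
M_\sigma=\begin{pmatrix}\log_\omega(\tilde x_1)&\cdots&\log_\omega(\tilde x_r)\\
\log_\eta(\tilde x_1)&\cdots&\log_\eta(\tilde x_r)\end{pmatrix}.
\end{equation}
The theorem of \cite{BSW} concerns single entries, and is presented there as the $1\times1$ case of a structural rank conjecture. We ask:
\[
\text{If $x_1,\dots,x_r$ are independent over $F$, are \emph{all} minors of $M_\sigma$ non-zero?}
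\]
For $r=2$ this is an abelian counterpart of the four exponentials problem. The general lower bounds for ranks in \cite{Wa88} do not exceed $1$ for such a matrix.

\subsection{A representative result}
\begin{thm}\label{thm:A}
Let $A/\Qb$ be an abelian variety, and let $F\subset\End^0(A)$ be a field of degree $\dim A$ with a real embedding. Let $x_1,\dots,x_r\in A(\Qb)$ be $F$-linearly independent in $A(\Qb)\otimes\Q$. Then for every prime $p$, every $\sigma$, and every choice of the basis and the lifts, all entries and all $2\times2$ minors of $M_\sigma$ are transcendental.
\end{thm}

The case $r=1$ contains \cite[Thm.~1.1]{BSW}. What is new is the assertion about determinants. We prove that they are not even $\Qb$-linear combinations of $1$, logarithms of algebraic numbers and abelian logarithms of algebraic points. The underlying result, Theorem \ref{thm:main}, holds for all abelian varieties and has no hypothesis on endomorphisms.

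\subsection{Some additional context}
Poonen \cite{Po} asked for the dimension of the $p$-adic closure $\overline\Gamma$ of a group $\Gamma$ of rational points on a commutative algebraic group (see also \cite{Pr}). The answer for Mordell--Weil groups of $\GL_2$-type is given in \cite{BSW}. We obtain it for the universal vector extension.

\begin{thm}\label{thm:B}
Let $A/\Q$ be an abelian variety and $E\subset\End^0_\Q(A)$ a field of degree $\dim A$. Let $\Gamma\subset A^\natural(\Q)$ be a finitely generated subgroup with $\Gamma\otimes\Q$ stable under $E$. Then for every prime $p$ the closure of $\Gamma$ in $A^\natural(\Q_p)$ has dimension $\min\{2\dim A,\ \rank\Gamma\}$.
\end{thm}

A second quadratic quantity attached to a point is its $p$-adic height. Its non-vanishing was proved by Bertrand \cite{Be82} for CM elliptic curves over $\Q$. For CM abelian varieties of higher dimension at ordinary primes, Burungale and Disegni \cite{BD} proved it generically in anticyclotomic families. Our method treats every point.

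\begin{thm}\label{thm:C}
Let $A$ be an abelian variety over a number field $K$, with complex multiplication over $\Qb$, and let $\varphi$ be a polarization over $K$. Let $h_p$ be the cyclotomic $p$-adic height pairing for the CM splitting of the Hodge filtration. (If $A$ has good ordinary reduction above $p$, this is the canonical pairing.) Then $h_p(x,\varphi x)$ is transcendental for every non-torsion $x\in A(K)$.
\end{thm}

Theorem \ref{thm:height} refines this to eigencomponents, and gives Schneider's non-degeneracy conjecture for CM abelian varieties whose Mordell--Weil group has rank one over a field of endomorphisms.

As in \cite{BSW}, the transcendence input is the $p$-adic analytic subgroup theorem \cite{Ma,FP1}. That theorem only detects linear relations. We make our quadratic expressions linear by a reciprocity law, which writes them in terms of logarithms on extensions of $A$ by $\Gm$. The ingredients have a long history. The reciprocity law is classical over $\C$, and $p$-adic forms of it are due to Coleman and Gross \cite{CG,Co}. The points on which we use it are in effect the deficient points of Jacquinot and Ribet \cite{JR}. The idea of combining endomorphisms with integrals of the third kind in transcendence theory is Bertrand's \cite{Be82,Be11}. Proposition \ref{prop:third} is a $p$-adic counterpart of results of W\"ustholz (see \cite{HW}), and the transcendence of single logarithms on simple abelian varieties is due to Bertrand and to Fuchs and Pham (see \cite[Thm.~2.3]{FP2}).

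One expects the logarithms to be algebraically independent (Conjecture \ref{conj}). \emph{We do not prove this.} In particular, a determinant with two holomorphic rows is not covered by our theorem, and Poonen's question for a general abelian variety remains open. In Section \ref{s:comp} we make \cite[Thm.~1.2]{BSW} unconditional in a range of ranks. For $\Gm$, a proof of the $p$-adic Schanuel conjecture has been announced by OpenAI (see \cite[\S1]{Bl}). We do not use it, and we know of no abelian analogue.

\section{Main results: statements}

Fix embeddings $\Qb\hookrightarrow\C$ and $\Qb\hookrightarrow\Qb_p$, and the branch of the logarithm with $\log_pp=0$.

\subsection{The set-up}\label{ss:setup}
Let $G/\Qb_p$ be a commutative algebraic group. Call a point \emph{bounded} if a sequence of its positive multiples tends to the origin. The logarithm is a functorial homomorphism from the bounded points to $\Lie G$, whose kernel is the torsion. All points of an abelian variety, or of a vector extension of one, are bounded. If $G$ is an extension of such a group by $\Gm$, every point becomes bounded after multiplication by a rational power of $p$ in $\Gm$, and we extend $\log$ to all points using $\log_pp=0$. For an invariant differential $\nu$ we write $\log_\nu=\nu\circ\log$.

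Let $A/\Qb$ be an abelian variety, with universal vector extension
\[
0\to V_A\to A^\natural\to A\to0,
\]
and put $H_A=\Lie A^\natural$. We use the following standard facts \cite{MM,De,Br}. The group $A^\natural$ is functorial in $A$, and its regular functions are constant. The dual of $H_A$ is $H^1_{\rm dR}(A)$. We have $A^\natural(\C)=H_1(A(\C),\C)/H_1(A(\C),\Z)$, and the resulting isomorphism $H_A\otimes\C=H_1(A(\C),\C)$ takes $V_A\otimes\C$ to $H^{0,-1}$. In particular $H_B\subset H_A$ for an abelian subvariety $B$, and $\End(A)\otimes\Qb$ acts faithfully on $H_A$.

Let $\CP$ be the Poincar\'e $\Gm$-torsor on $A\times A^\vee$. We use it to identify $A^{\vee\vee}$ with $A$. Its de Rham Chern class is a pairing $\Phi=\Phi_A:H_A\times H_{A^\vee}\to\Qb$, whose sign is fixed in Section \ref{s:rec}. Over $\C$ it is $\pm2\pi i$ times the duality pairing on homology. For a homomorphism $u:A\to B$,
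\begin{equation}\label{eq:Phi}
\Phi_B(uv,w)=\Phi_A(v,u^\vee w),\qquad \Phi_{A^\vee}(w,v)=-\Phi_A(v,w).
\end{equation}

\begin{defn}
A \emph{Hodge form} on $H_A$ is a quadratic form $Q_f(v)=\Phi(v,fv)$ with $f\in\Hom(A,A^\vee)\otimes\Qb$.
\end{defn}
By \eqref{eq:Phi} we have $Q_{f^\vee}=-Q_f$, so $Q_f=0$ if $f=f^\vee$.

For $x\in A(\Qb)$, let $A_x$ be the smallest abelian subvariety containing a non-zero multiple of $x$. Finally, let $\CL\subset\Qb_p$ be the $\Qb$-span of $1$, the numbers $\log_p\alpha$ with $\alpha\in\Qb^\times$, and the numbers $\log_\omega(z)$, where $B$ runs over \emph{all} abelian varieties over $\Qb$, $z\in B^\natural(\Qb)$ and $\omega\in H^1_{\rm dR}(B)$. A number outside $\CL$ is transcendental.

\subsection{Main results}
\begin{thm}\label{thm:main}
Let $A/\Qb$ be an abelian variety, let $\tilde x\in A^\natural(\Qb)$ lie above $x$, and put $\xi=\log\tilde x$.
\begin{itemize}
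\item[(i)] For $\omega\in H^1_{\rm dR}(A)$, we have $\omega(\xi)\in\Qb$ if and only if $\omega$ vanishes on $H_{A_x}$.
\item[(ii)] For a Hodge form $Q$, we have $Q(\xi)\in\CL$ if and only if $Q$ vanishes on $H_{A_x}$.
\end{itemize}
In particular, if $A_x=A$ then $\xi$ is not a zero of any non-zero polynomial over $\Qb$ of degree at most two whose quadratic part is a Hodge form.
\end{thm}

Part (i) is a standard consequence of the analytic subgroup theorem. The content is in part (ii).

\subsection{Applications to $\GL_2$-type abelian varieties}
Let $E\subset\End^0(A)$ be a field of degree $\dim A$. We say that $(A,E)$ is \emph{balanced} if each eigenspace $\Omega_\sigma\subset\Omega^1_A$ is a line. For a point $x$, we write $EA_x$ for the smallest $E$-stable abelian subvariety containing $A_x$, stability being understood up to isogeny.

\begin{thm}\label{thm:GL2}
Suppose that $(A,E)$ is balanced. Let $x_1,\dots,x_r\in A(\Qb)$, and define $M_\sigma$ by \eqref{eq:M}.
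\begin{itemize}
\item[(i)] If $EA_{x_j}=A$, then both entries in column $j$ of $M_\sigma$ are transcendental.
\item[(ii)] The minor formed by columns $j$ and $k$ lies in $\CL$ if and only if $x_j,x_k$ are $E$-linearly dependent or $EA_{x_j}+EA_{x_k}\ne A$.
\item[(iii)] If $x_1,\dots,x_r$ are linearly independent over $\End(A)$, then $1$, the entries of all the $M_\sigma$, and the $2\times2$ minors of all the $M_\sigma$ are linearly independent over $\Qb$.
\end{itemize}
\end{thm}

Note that the condition in (ii) depends on neither $p$ nor $\sigma$.

\subsubsection{An example}
The result has content already when $E=\Q$. Take the elliptic curve $y^2+y=x^3+x^2-2x$ of conductor $389$, with its independent points $(0,0)$ and $(-1,1)$. At every prime $p$, the determinant of their integrals of the first and second kinds is transcendental. Any two rational lifts of these points generate a subgroup with open closure in the surface $A^\natural(\Q_p)$.

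\subsection{Application to $p$-adic heights}\label{ss:heights}
Suppose that $A/\Qb$ has CM, so that $\End^0(A)$ contains a commutative semisimple algebra $R$ of dimension $2\dim A$. Then $H_A$ is a sum of distinct characters of $R$. Hence $V_A$ has a unique $R$-stable complement $W_A$, the \emph{CM splitting}, and the projection $\pi_A$ onto $V_A$ along $W_A$ lies in $\End(A)\otimes\Qb$. By uniqueness $W_A\otimes\C=H^{-1,0}$. So $\pi_A$ does not depend on $R$, and for homomorphisms $u:A\to B$ of CM abelian varieties
\begin{equation}\label{eq:pi}
u\pi_A=\pi_Bu,\qquad \pi_A^\vee=1-\pi_{A^\vee}.
\end{equation}

We recall the height attached to this splitting \cite{Za,Co}. For $y\in A^\vee$, the restriction $G_y$ of $\CP$ to $A\times\{y\}$ is an extension of $A$ by $\Gm$. An invariant differential on $G_y$ is \emph{normalized} if it restricts to $dt/t$ on $\Gm$. The lifts $\tilde y\in(A^\vee)^\natural$ of $y$ correspond to the normalized differentials $\nu_{\tilde y}$ on $G_y$ \cite{MM}. Each $y\in A^\vee(\Qb_p)$ has a unique lift $y_W$ with logarithm in $W_{A^\vee}\otimes\Qb_p$, and the local height of $e\in G_y(\Qb_p)$ is
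\[
\psi_A(e)=\nu_{y_W}(\log e).
\]
Now let $A$ be defined over a number field $K$. For $x\in A(K)$, $y\in A^\vee(K)$ and any $e\in\CP(K)$ above $(x,y)$,
\begin{equation}\label{eq:height}
h_p(x,y)=\sum_{\kappa:K\hookrightarrow\Qb}\psi_{A^\kappa}(\kappa e)+\sum_{v\nmid p\infty}n_v(e)\log_p\mathrm Nv .
\end{equation}
Here the $n_v(e)$ are N\'eron's local symbols, which are rational and almost all zero. If $A$ has good ordinary reduction above $p$, the unit root subspace is a complement to the Hodge filtration stable under endomorphisms. It is therefore the CM splitting, and up to normalization $h_p$ is the pairing of Schneider \cite{Sc} and Mazur--Tate \cite{MT} (see \cite{Co,IW}).

Let $h_\infty$ be the absolute N\'eron--Tate pairing. Extend $h_p$ and $h_\infty$ to $\Qb$-linear forms on $A(K)\otimes A^\vee(K)\otimes\Qb$.

\begin{thm}\label{thm:height}
Let $A/K$ have CM over $\Qb$, and let $z\in A(K)\otimes A^\vee(K)\otimes\Qb$. If $h_\infty(z)\ne0$, then $h_p(z)\notin\CL$.
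\end{thm}

Theorem \ref{thm:C} is the case $z=x\otimes\varphi x$. The algebraic coefficients allow projection to eigencomponents for a Hecke field or for a ring class character.

\begin{cor}\label{cor:Sch}
If moreover $A(K)\otimes\Q$ has dimension one over a field $E\subset\End_K^0(A)$, then $h_p$ is non-degenerate.
\end{cor}
\begin{proof}
Both $A(K)\otimes\Qb$ and $A^\vee(K)\otimes\Qb$ are sums of lines indexed by the embeddings of $E$, which acts on the second space by duality. By functoriality both pairings are diagonal in these decompositions. The diagonal entries of $h_\infty$ are non-zero, and so are those of $h_p$ by the theorem.
\end{proof}

\section{The $p$-adic analytic subgroup theorem}

We need the theorem for general commutative groups (\cite{Ma}, \cite[Thm.~2.2]{FP1}), in the following form.

\begin{thm}\label{thm:AST}
Let $G/\Qb$ be a commutative algebraic group, $\gamma\in G(\Qb)$ a bounded point, and $\nu$ an invariant differential defined over $\Qb$. If $\log_\nu(\gamma)=0$, then some non-zero multiple of $\gamma$ lies in a connected algebraic subgroup $G'\subset G$ with $\nu|_{\Lie G'}=0$.
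\end{thm}

We apply it to logarithms of the third kind. For $x\in A(\Qb)$ and $y\in A^\vee(\Qb)$, choose $e\in G_y(\Qb)$ above $x$ and a normalized differential $\nu$ on $G_y$ defined over $\Qb$. Put
\[
\lambda_A(x,y)=\log_\nu(e)\in\Qb_p/\CL .
\]
The choices do not matter, since $e$ is unique up to $\Qb^\times$ and $\nu$ up to $\Omega^1_A$. The symbol is clearly additive in $x$. It is also additive in $y$: under the Baer sum map $G_y\times_AG_{y'}\to G_{y+y'}$, a normalized differential pulls back to $\nu+\nu'$ plus an element of $\Omega^1_A$. For $u:A\to B$ we have $u^*G_y=G_{u^\vee y}$, whence
\begin{equation}\label{eq:funct}
\lambda_B(ux,y)=\lambda_A(x,u^\vee y).
\end{equation}

\begin{prop}\label{prop:third}
Suppose that $A_x=A$ and that $y_1,\dots,y_m\in A^\vee(\Qb)$ are $\Z$-linearly independent. Then the $\lambda_A(x,y_j)$ are $\Qb$-linearly independent in $\Qb_p/\CL$.
\end{prop}

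\begin{proof}
Choose bounded algebraic points $e_j\in G_{y_j}$ above $x$, and normalized differentials $\nu_j$ over $\Qb$. Suppose that $\sum c_j\log_{\nu_j}(e_j)\in\CL$ with $c_j\in\Qb$. This number is then $\log_\omega(z)$ for a bounded algebraic point $z$ and an invariant differential $\omega$ over $\Qb$ on some group $G_0=B^\natural\times\Gm^n\times\Ga$. Put
\[
G=(G_{y_1}\times_A\cdots\times_AG_{y_m})\times G_0,\qquad
\gamma=((e_j),z),\qquad \nu=\sum c_j\nu_j-\omega,
\]
and let $G'$ be given by Theorem \ref{thm:AST}. Let $T=\Gm^m$ be the torus of the first factor. Since $\nu$ restricts to $\sum c_j\,dt_j/t_j$ on $T$, it suffices to prove that $T\subset G'$.

The group $G$ is an extension of $A\times B$ by the linear group $N=T\times\Gm^n\times V_B\times\Ga$. Let $D$ be the image of $G'$ in $A\times B$, and let $G_D$ be the inverse image of $D$ in $G$. Since $A_x=A$, the projection $D\to A$ is surjective, so $A^\vee\to D^\vee$ has finite kernel.

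The group $G_D/G'$ is a quotient of $N$, hence the product of a torus and a vector group. If $T\not\subset G'$, there is therefore a character $\chi$ of $G_D$ whose restriction $(a_j)\in\Z^m$ to $T$ is non-zero. The push-out of $G_D$ along $\chi|_N$ is an extension of $D$ by $\Gm$ which is split by $\chi$. Its class in $D^\vee$ is the image of $\sum a_jy_j$, because $\Gm^n$ is a direct factor of $G_D$ and vector groups have no non-trivial characters. So $\sum a_jy_j$ is torsion, a contradiction.
\end{proof}

For $x\in A(\Qb)$, let
\[
\Lambda_x:\Hom(A,A^\vee)\otimes\Qb\longrightarrow\Qb_p/\CL
\]
be the $\Qb$-linear extension of $f\mapsto\lambda_A(x,fx)$.

\begin{cor}\label{cor:inj}
Let $i:A_x\to A$ be the inclusion. If $\Lambda_x(f)=0$, then $i^\vee fi=0$.
\end{cor}
\begin{proof}
Write $mx=i(c)$ with $m\neq0$. By \eqref{eq:funct}, $m^2\Lambda_x(f)=\Lambda_c(i^\vee fi)$. No non-zero homomorphism from $A_x$ sends $c$ to a torsion point. So evaluation at $c$ takes a $\Z$-basis of $\Hom(A_x,A_x^\vee)$ to independent points, and $\Lambda_c$ is injective by Proposition \ref{prop:third}.
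\end{proof}

\section{A reciprocity law}\label{s:rec}

Put $X=A^\natural$ and $Y=(A^\vee)^\natural$, and let $\CP^\natural$ be the pull-back of $\CP$ to $X\times Y$. It is a biextension. Thus it has a law $+_1$ making each fibre $\CP^\natural_{\cdot,\tilde y}$ an extension of $X$ by $\Gm$, and a compatible law $+_2$ making each $\CP^\natural_{\tilde x,\cdot}$ an extension of $Y$ by $\Gm$. The two unit sections agree above the origin.

By Deligne \cite[10.2.7]{De}, $\CP^\natural$ has a canonical connection over $\Qb$ for which both laws are horizontal. That is, there is a $\Gm$-invariant $1$-form $\mu$ on $\CP^\natural$, equal to $dt/t$ along the fibres, such that
\begin{equation}\label{eq:add}
(+_j)^*\mu=\mathrm{pr}_1^*\mu+\mathrm{pr}_2^*\mu\qquad(j=1,2).
\end{equation}
In particular $\mu$ vanishes along both unit sections. The curvature $d\mu$ is a $2$-form on $X\times Y$. It is invariant because the regular functions on $X\times Y$ are constant, and it represents the Chern class of $\CP$. In linear coordinates $z_a$ on $H_A$ and $w_b$ on $H_{A^\vee}$ we therefore have
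\[
d\mu=\sum\Phi_{ab}\,dz_a\wedge dw_b,\qquad\text{where }\Phi(z,w)=\sum\Phi_{ab}z_aw_b .
\]
This fixes the sign of $\Phi$.

By \eqref{eq:add}, $\mu$ restricts to an invariant differential on each of the groups $\CP^\natural_{\cdot,\tilde y}$ and $\CP^\natural_{\tilde x,\cdot}$. For $e\in\CP^\natural(\Qb_p)$ above $(\tilde x,\tilde y)$, let $\ell_1(e)$ and $\ell_2(e)$ be the values of $\log_\mu(e)$ computed in these two groups.

\begin{lem}\label{lem:descend}
The restriction of $\mu$ to $\CP^\natural_{\cdot,\tilde y}$ is the pull-back of the differential $\nu_{\tilde y}$ on $G_y$. Hence $\ell_1(e)$ depends only on $\tilde y$ and on the image of $e$ in $\CP$. The same holds for $\ell_2$ with the roles of $A$ and $A^\vee$ exchanged.
\end{lem}
\begin{proof}
The kernel of $\CP^\natural_{\cdot,\tilde y}\to G_y$ is $V_A$. The restriction of $\mu$ to it is a linear form on $V_A$ which depends regularly on $\tilde y\in Y$, and so is independent of $\tilde y$. For $\tilde y=0$ the kernel lies in a unit section, so the form is zero. Thus $\mu$ descends to a normalized differential on $G_y$. Its difference with $\nu_{\tilde y}$ is a regular map $Y\to\Omega^1_A$ vanishing at the origin, hence is zero.
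\end{proof}

\begin{prop}\label{prop:rec}
For every $e\in\CP^\natural(\Qb_p)$ above $(\tilde x,\tilde y)$,
\[
\ell_2(e)-\ell_1(e)=\Phi(\log\tilde x,\log\tilde y).
\]
\end{prop}

\begin{proof}
Each law is a homomorphism for the other, so by \eqref{eq:add} both $\ell_1$ and $\ell_2$ are additive for both laws. Also $\ell_j(te)=\log_pt+\ell_j(e)$. Hence $\ell_2-\ell_1$ is a biadditive function of $(\tilde x,\tilde y)$. On passing to multiples, it suffices to prove the identity near the origin in $(X\times Y)(L)$, where $L$ is any sufficiently large finite extension of $\Q_p$.

Use the logarithms $(z,w)$ as coordinates there. All functions below are convergent power series, and we shrink the neighbourhood finitely many times. Choose an analytic section $s(z,w)$ of $\CP^\natural$ with $s(0,0)$ the unit. The form $s^*\mu-\Phi(z,dw)$ is closed, so it equals $dg$ for a power series $g$ without constant term. Replacing $s$ by $\exp(-g)s$, we get
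\[
s^*\mu=\Phi(z,dw).
\]
Write $s(z,w)+_1s(z',w)=c(z,z',w)\,s(z+z',w)$. By \eqref{eq:add},
\[
\Phi(z,dw)+\Phi(z',dw)=dc/c+\Phi(z+z',dw).
\]
So $dc=0$, and $c=c(0,0,0)=1$. Thus for fixed $w$ the map $z\mapsto s(z,w)$ is an analytic homomorphism along which $\mu$ vanishes. It follows that $\ell_1(s(z,w))=0$.

The section $s'=\exp(-\Phi(z,w))\,s$ satisfies $s'^*\mu=-\Phi(dz,w)$. The same argument for $+_2$ gives $\ell_2(s'(z,w))=0$. Therefore $\ell_2(s(z,w))=\Phi(z,w)$, as required.
\end{proof}

\begin{cor}\label{cor:rec}
Let $\tilde x\in A^\natural(\Qb)$ lie above $x$, and put $\xi=\log\tilde x$. For all $f\in\Hom(A,A^\vee)\otimes\Qb$,
\[
Q_f(\xi)=\Lambda_x(f^\vee-f)\quad\text{in }\Qb_p/\CL .
\]
\end{cor}
\begin{proof}
By linearity we may assume $f\in\Hom(A,A^\vee)$. Take an algebraic point $e$ above $(\tilde x,f\tilde x)$. By Lemma \ref{lem:descend}, $\ell_1(e)$ represents $\lambda_A(x,fx)$ and $\ell_2(e)$ represents $\lambda_{A^\vee}(fx,x)$. The latter equals $\lambda_A(x,f^\vee x)$ by \eqref{eq:funct}. Now apply Proposition \ref{prop:rec}.
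\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{thm:main}}
Let $i:A_x\to A$ be the inclusion. Write $mx=i(c)$ with $m\ne0$, and lift $c$ to $\tilde c\in A_x^\natural(\Qb)$. Then
\[
m\xi=\log\tilde c+v,\qquad\text{with }\log\tilde c\in H_{A_x}\otimes\Qb_p\ \text{ and }\ v\in V_A(\Qb).
\]
Expanding $\omega$ or $Q$ at this sum proves the `if' assertions.

Suppose that $\omega(\xi)$ is algebraic. Then so is $\beta=\log_\omega(\tilde c)$. Apply Theorem \ref{thm:AST} to $G=A_x^\natural\times\Ga$, the point $(\tilde c,1)$ and the form $\omega-\beta\,dt$. The subgroup $G'$ surjects onto $A_x$, so $G/G'$ is affine. Since $A_x^\natural$ has only constant regular functions, it lies in $G'$. Hence $\omega$ vanishes on $H_{A_x}$, proving (i).

Suppose that $Q_f(\xi)\in\CL$. Then $\Lambda_x(f^\vee-f)=0$ by Corollary \ref{cor:rec}. By Corollary \ref{cor:inj}, the element $g=i^\vee fi$ satisfies $g^\vee=g$. The restriction of $Q_f$ to $H_{A_x}$ is $Q_g$ by \eqref{eq:Phi}, so it is zero. This proves (ii). For the last assertion, apply (ii) to the quadratic part and then (i) to the linear part.\qed

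\subsection{Proof of Theorem \ref{thm:GL2}}
Put $U=H_1(A(\C),\Q)$, a plane over $E$, and fix a non-zero alternating $E$-bilinear form $\delta:U\times U\to E$. Let $\omega,\eta$ be the chosen basis of $H^1_{\rm dR}(A)_\sigma$, and put
\[
\delta_\sigma(v,w)=\omega(v)\eta(w)-\eta(v)\omega(w)\qquad(v,w\in H_A).
\]
Over $\C$ this is a non-zero multiple of the bilinear extension of $\sigma\circ\delta$.

We first show that $\delta_\sigma$ is a Hodge form on $H_{A\times A}$. Since $(A,E)$ is balanced, each eigenspace of $U\otimes\C$ is the sum of a line of type $(-1,0)$ and a line of type $(0,-1)$. So for $a\in E$ both $H^{-1,0}$ and $H^{0,-1}$ are isotropic for the rational form $\Tr_{E/\Q}(a\delta)$. This form therefore defines a morphism of Hodge structures $U\to H_1(A^\vee(\C),\Q)$, that is, an element of $\Hom(A,A^\vee)\otimes\Q$. The $\C$-span of the forms $\Tr_{E/\Q}(a\delta)$ contains $\delta_\sigma$. As $\delta_\sigma$, $\Phi$ and all homomorphisms are defined over $\Qb$, there is $f_\sigma\in\Hom(A,A^\vee)\otimes\Qb$ with $\delta_\sigma(v,w)=\Phi(v,f_\sigma w)$. So $\delta_\sigma$ is the Hodge form of $(v,w)\mapsto(f_\sigma w,0)$.

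For (i), the hypothesis says that $H_1(A_{x_j}(\C),\Q)$ spans $U$ over $E$. Then $H_{A_{x_j}}$ surjects onto the $\sigma$-component of $H_A$, and Theorem \ref{thm:main}(i) applies.

For (ii), put $B=(A\times A)_{(x_j,x_k)}$, and let $N\subset U\times U$ be the $E$-span of $H_1(B(\C),\Q)$. The projection of $H_B\otimes\C$ to the $\sigma$-component is $N\otimes_{E,\sigma}\C$. By Theorem \ref{thm:main}(ii), the minor lies in $\CL$ if and only if $\delta(v,w)=0$ for all $(v,w)\in N$. A linear space of singular $2\times2$ matrices has a common kernel vector or has all its images in a common line. So the condition holds exactly in the following two cases.
\begin{itemize}
\item There is $(a,b)\ne0$ in $E^2$ with $av+bw=0$ on $N$. Equivalently $(a,b):A\times A\to A$ kills $B$, that is, $ax_j+bx_k=0$ in $A(\Qb)\otimes\Q$.
\item The sum of the two projections of $N$ is a proper subspace of $U$. This sum is the homology of $EA_{x_j}+EA_{x_k}$.
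\end{itemize}

For (iii), every proper abelian subvariety of $A^r$ is killed by a non-zero homomorphism to $A$. So $(A^r)_{(x_1,\dots,x_r)}=A^r$. The constant $1$, the entries and the minors are linearly independent as polynomials on $H_{A^r}$, and the minors are Hodge forms. The last assertion of Theorem \ref{thm:main} concludes the proof.\qed

\subsection{Proof of Theorem \ref{thm:A}}
Let $\sigma_0$ be a real embedding of $F$. By Theorem \ref{thm:GL2}, it suffices to check that $A$ has no $F$-stable abelian subvariety other than $0$ and $A$, and that $(A,F)$ is balanced.

The homology of such a subvariety would be an $F$-line. Its $\sigma_0$-component would be a complex line of pure Hodge type which is stable under complex conjugation. This is impossible in odd weight.

Next, let $T$ be the image of the Hodge group of $A$ under $\det_F$. It is a $\Q$-subtorus of $\mathrm{Res}_{F/\Q}\Gm$. It is anisotropic over $\mathbb R$, being a quotient of the connected centre of the Hodge group. The character $\sigma_0$ is defined over $\mathbb R$, so it is trivial on $T$, and so are its Galois conjugates $\sigma$. On the circle defining the Hodge structure, $\sigma\circ\det_F$ is $t\mapsto t^{2\dim\Omega_\sigma-2}$. Hence $\dim\Omega_\sigma=1$.\qed

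\subsection{Proof of Theorem \ref{thm:B}}
The $\Q$-spaces $\Lie A$ and $V_A(\Q)$ are lines over $E$, so $(A,E)$ is balanced. If $x\in A(\Q)$ is non-torsion, then $EA_x$ is defined over $\Q$ and its Lie algebra is a non-zero $E$-subspace of $\Lie A$. So $EA_x=A$.

The dimension of $\overline\Gamma$ is that of the $\Qb_p$-span of $\log\Gamma$, and this span is the sum of its $\sigma$-components. Put $s=\dim_E(\Gamma\otimes\Q)$. Each component has dimension at most $\min\{2,s\}$, and we must prove equality. Choose the basis $\omega,\eta$ with $\omega$ holomorphic. For non-torsion $x\in A(\Q)$ we have $\log_\omega(x)\ne0$ by Theorem \ref{thm:GL2}(i). For non-zero $v\in V_A(\Q)$ we have $\omega(v)=0$ and $\eta(v)\ne0$. This settles the case $s\le1$, and also the case where $s\geq2$ and $\Gamma\otimes\Q$ contains $V_A(\Q)$. In the remaining case $\Gamma$ contains two points with $E$-independent images in $A(\Q)$, and Theorem \ref{thm:GL2}(ii) applies.\qed

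\subsection{Proof of Theorem \ref{thm:height}}
We first compute a local height modulo $\CL$. Let $e\in\CP(\Qb)$ lie above $(x,y)$, and choose algebraic lifts $\tilde x,\tilde y$, with logarithms $\xi,\zeta$. Then $\log y_W=\zeta-\pi_{A^\vee}\zeta$. Let $e'$ and $e_W$ be the points of $\CP^\natural$ defined by $e$ above $(\tilde x,\tilde y)$ and $(\tilde x,y_W)$. By Lemma \ref{lem:descend} we have $\psi_A(e)=\ell_1(e_W)$ and $\ell_2(e_W)=\ell_2(e')$. Applying Proposition \ref{prop:rec} at both points gives
\begin{equation}\label{eq:local}
\psi_A(e)=\ell_1(e')+\Phi(\xi,\pi_{A^\vee}\zeta)\equiv\lambda_A(x,y)+\Phi(\xi,\pi_{A^\vee}\zeta)\pmod{\CL}.
\end{equation}

Write $z=\sum_jx_j\otimes y_j\otimes c_j$. We collect all the conjugate points in one CM abelian variety over $\Qb$:
\[
B=\prod_{\kappa,j}\bigl(A^\kappa\times(A^\kappa)^\vee\bigr),\qquad b=(\kappa x_j,\kappa y_j)_{\kappa,j}\in B(\Qb).
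\]
Let $q_{\kappa,j}:B\to A^\kappa$ and $q'_{\kappa,j}:B\to(A^\kappa)^\vee$ be the projections, and put
\[
f=\sum_{\kappa,j}c_j\,q_{\kappa,j}^\vee\,q'_{\kappa,j}\in\Hom(B,B^\vee)\otimes\Qb .
\]
The N\'eron--Tate pairing is functorial and Galois invariant, so $h_\infty(b,fb)=[K:\Q]\,h_\infty(z)$.

The second sum in \eqref{eq:height} lies in $\CL$. Let $\tilde b$ be an algebraic lift of $b$. Summing \eqref{eq:local} and using \eqref{eq:Phi} and \eqref{eq:funct}, we get
\[
h_p(z)\equiv\Lambda_b(f)+Q_{\pi_{B^\vee}f}(\log\tilde b)\pmod{\CL}.
\]
By \eqref{eq:pi} we have $\pi_{B^\vee}f=f\pi_B$ and $(\pi_{B^\vee}f)^\vee=f^\vee(1-\pi_B)$. So Corollary \ref{cor:rec} yields
\[
h_p(z)\equiv\Lambda_b\bigl(f+f^\vee(1-\pi_B)-f\pi_B\bigr)=\Lambda_b\bigl((f+f^\vee)(1-\pi_B)\bigr).
\]

Suppose that $h_p(z)\in\CL$. Let $i:D=B_b\to B$ be the inclusion, and put $g=i^\vee(f+f^\vee)i$, so that $g^\vee=g$. Corollary \ref{cor:inj} and \eqref{eq:pi} give $g(1-\pi_D)=0$. The dual of this equation is $\pi_{D^\vee}g=0$, that is, $g\pi_D=0$. Hence $g=0$. Writing $mb=i(c)$ with $m\ne0$, we find
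\[
2m^2\,h_\infty(b,fb)=h_\infty(c,gc)=0 .
\]
Therefore $h_\infty(z)=0$.\qed

\section{Complements}\label{s:comp}

\subsection{The holomorphic blocks}
We return to the matrices of holomorphic logarithms in \cite[\S5]{BSW}, whose ranks are determined there under the structural rank conjecture. Part of that result can be made unconditional by Waldschmidt's algebraic subgroup theorem \cite[Thm.~4.1]{Wa88}. For a simple abelian variety $A/\Qb$ of dimension $g$, its $p$-adic case reads as follows. Let $\CV\subsetneq\Lie A\otimes\C_p$ be a subspace containing a $\Qb$-subspace $W\subset\Lie A$ and the logarithms of a subgroup of $A(\Qb)$ of rank $\ell$. Then
\begin{equation}\label{eq:Wa}
(\ell+2g)(g-\dim\CV)\le2g\,(g-\dim W).
\end{equation}
The bound in \cite{Wa11} is the case $W=0$. Another choice of $W$ isolates each eigencomponent.

\begin{prop}\label{prop:rank}
Let $A/\Qb$ be simple and let $F\subset\End^0(A)$ be a field. Put $n=2g/[F:\Q]$ and $d_\sigma=\dim\Omega_\sigma$. Let $x_1,\dots,x_r\in A(\Qb)$ be $F$-linearly independent, and let $\rho_\sigma$ be the rank of $(\log_{\omega_i}(x_j))$ for a basis $(\omega_i)$ of $\Omega_\sigma$. Then
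\[
\rho_\sigma\ge\frac{d_\sigma r}{r+n}.
\]
In particular $\rho_\sigma=d_\sigma$ if $r>n(d_\sigma-1)$.
\end{prop}
\begin{proof}
We may assume $\rho_\sigma<d_\sigma$. Let $W$ be the sum of the eigenspaces of $\Lie A$ other than that of $\sigma$, and let $\CV$ be spanned by $W$ and the $\log x_j$. Then $\CV$ is $F$-stable, so we may take $\ell=r[F:\Q]$. Dividing \eqref{eq:Wa} by $[F:\Q]$ gives $(r+n)(d_\sigma-\rho_\sigma)\le nd_\sigma$.
\end{proof}

Suppose that $F$ is totally real, and put $d=g/[F:\Q]$. The conclusion of \cite[Thm.~1.2]{BSW} then holds unconditionally for $r>2d(d-1)$, whereas the bound of \cite{Wa11} requires $r>2d(g-1)$. For $d=2$, five points suffice whatever the dimension.

\subsection{What remains}
Theorem \ref{thm:main} is a step towards the following expected statement.

\begin{conj}\label{conj}
If $A_x=A$, then the $2\dim A$ coordinates of $\log\tilde x$ in a basis of $H_A$ are algebraically independent over $\Qb$.
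\end{conj}

This would give $\rho_\sigma=\min\{d_\sigma,r\}$ whenever $F=\End^0(A)$. Our argument stops at Hodge forms, because it needs a homomorphism $A\to A^\vee$ in order to produce an extension by $\Gm$. A minor with two holomorphic rows has Hodge type $(2,0)$, and does not come from one.

\begin{remark}
The structural rank in \cite[Conj.~5.2]{BSW} should be taken over $\Qb$ rather than $\Q$. Let $P,P'$ be points which are independent over $\Z[i]$ on an elliptic curve with CM by $\Z[i]$, and let $u,u'$ be their logarithms. On the square of the curve, the points $(P,P')$ and $(iP,iP')$ give the matrix $\left(\begin{smallmatrix}u&iu\\u'&iu'\end{smallmatrix}\right)$. It has rank one, although its entries are $\Q$-linearly independent. This does not affect the applications in \cite{BSW}, where the entries are independent over $\Qb$.
\end{remark}

\begin{thebibliography}{BSW99}
\bibitem[BDP]{BDP} M. Bertolini, H. Darmon and K. Prasanna, \emph{Generalized Heegner cycles and $p$-adic Rankin $L$-series}, Duke Math. J. 162 (2013).
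\bibitem[Be82]{Be82} D. Bertrand, \emph{Valeurs de fonctions th\^eta et hauteurs $p$-adiques}, S\'eminaire de Th\'eorie des Nombres, Paris 1980--81, Progr. Math. 22, 1982.
\bibitem[Be11]{Be11} D. Bertrand, \emph{Special points and Poincar\'e bi-extensions}, with an appendix by B. Edixhoven, arXiv:1104.5178.
\bibitem[Bl]{Bl} A. Bleybel, \emph{Varying-prime rigidity for $p$-adic exponentials and abelian formal groups}, arXiv:2612.39936.
\bibitem[Br]{Br} M. Brion, \emph{Anti-affine algebraic groups}, J. Algebra 321 (2009).
\bibitem[BD]{BD} A. Burungale and D. Disegni, \emph{On the non-vanishing of $p$-adic heights on CM abelian varieties, and the arithmetic of Katz $p$-adic $L$-functions}, Ann. Inst. Fourier 70 (2020).
\bibitem[BSW]{BSW} A. Burungale, C. Skinner and X. Wan, \emph{A refined non-vanishing of the $p$-adic logarithm of a rational point on an abelian variety}, arXiv:2603.20886.
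\bibitem[Co]{Co} R. Coleman, \emph{The universal vectorial bi-extension and $p$-adic heights}, Invent. Math. 103 (1991).
\bibitem[CG]{CG} R. Coleman and B. Gross, \emph{$p$-adic heights on curves}, Adv. Stud. Pure Math. 17, 1989.
\bibitem[De]{De} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974).
\bibitem[FP1]{FP1} C. Fuchs and D. H. Pham, \emph{The $p$-adic analytic subgroup theorem revisited}, $p$-Adic Numbers Ultrametric Anal. Appl. 7 (2015).
\bibitem[FP2]{FP2} C. Fuchs and D. H. Pham, \emph{Some applications of the $p$-adic analytic subgroup theorem}, arXiv:1412.1248.
\bibitem[HW]{HW} A. Huber and G. W\"ustholz, \emph{Transcendence and linear relations of $1$-periods}, Cambridge Univ. Press, 2022.
\bibitem[IW]{IW} A. Iovita and A. Werner, \emph{$p$-adic height pairings on abelian varieties with semistable ordinary reduction}, J. reine angew. Math. 564 (2003).
\bibitem[JR]{JR} O. Jacquinot and K. Ribet, \emph{Deficient points on extensions of abelian varieties by $\Gm$}, J. Number Theory 25 (1987).
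\bibitem[Ma]{Ma} T. Matev, \emph{The $p$-adic analytic subgroup theorem and applications}, arXiv:1010.3156.
\bibitem[MM]{MM} B. Mazur and W. Messing, \emph{Universal extensions and one dimensional crystalline cohomology}, Lecture Notes in Math. 370, 1974.
\bibitem[MT]{MT} B. Mazur and J. Tate, \emph{Canonical height pairings via biextensions}, Arithmetic and Geometry I, Progr. Math. 35, 1983.
\bibitem[Po]{Po} B. Poonen, \emph{The $p$-adic closure of a subgroup of rational points on a commutative algebraic group}, arXiv:0711.5028.
\bibitem[Pr]{Pr} D. Prasad, \emph{Some questions in Diophantine approximation: real and $p$-adics}, arXiv:2505.15744.
\bibitem[Sc]{Sc} P. Schneider, \emph{$p$-adic height pairings I}, Invent. Math. 69 (1982).
\bibitem[Wa88]{Wa88} M. Waldschmidt, \emph{On the transcendence method of Gel'fond and Schneider in several variables}, New Advances in Transcendence Theory, Cambridge Univ. Press, 1988.
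\bibitem[Wa11]{Wa11} M. Waldschmidt, \emph{On the $p$-adic closure of a subgroup of rational points on an Abelian variety}, Afrika Mat. 22 (2011); arXiv:1012.4823.
\bibitem[Za]{Za} Yu. Zarhin, \emph{$p$-adic heights on abelian varieties}, S\'eminaire de Th\'eorie des Nombres, Paris 1987--88, Progr. Math. 81, 1990.
\end{thebibliography}
\end{document}
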